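\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\n}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\pit}{\tilde{\pi}}

\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace{\fill}$\square$}
\newcommand{\ra}{\rightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title{Wintenberger's Functor for Arithmetically Profinite Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
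\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$.  We show that a
compact group $G$ of automorphisms of $k((T))$ arises from a Galois
extension of a local field by the field of norms construction if and
only if its Hasse-Herbrand function is unbounded.  More precisely, the
field of norms is an equivalence between the category of
arithmetically profinite Galois extensions and the category of such
group actions.  Wintenberger proved this for abelian $p$-adic Lie
groups, and Keating for abelian groups when $k$ is finite.  Here there
is no restriction on $p$, on $k$, or on the structure of $G$.  We also
show that every compact solvable group satisfies the condition.
\end{abstract}

\section{Introduction}

Fix a prime $p$.  By a local field we mean a complete discretely
valued field whose residue field is perfect of characteristic $p$.  A
Galois extension $E$ of a local field $F$ is arithmetically profinite
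(APF) if all the upper ramification subgroups of $\Gal(E/F)$ are open.
Let $\A$ be the category of APF Galois extensions $E/F$, where finite
extensions are admitted only in characteristic $p$.  The morphisms
from $E/F$ to $E'/F'$ are the continuous embeddings $\rho:E\ra E'$
with the following properties:
\begin{enumerate}
\item The extension $E'/\rho(E)$ is finite and separable.
\item $\rho(F)\subset F'$, and $F'/\rho(F)$ is finite and separable.
\end{enumerate}

For a local field $K$ let $\Aut(K)$ be the group of continuous
automorphisms of $K$, and for $\gamma\in\Aut(K)$ put
$i_K(\gamma)=\inf_{a\in\O_K}v_K(\gamma(a)-a)-1$.  We topologize
$\Aut(K)$ by taking the subgroups $\{\gamma:i_K(\gamma)\ge x\}$ as a
basis of neighborhoods of the identity.  If $G\le\Aut(K)$ is compact
then $G[x]=\{\gamma\in G:i_K(\gamma)\ge x\}$ has finite index in $G$,
and we put
\begin{equation}
\phi_G(x)=\int_0^x\frac{dt}{|G[0]:G[t]|}.
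\end{equation}
We call $G$ an APF group if $\phi_G$ is unbounded (cf.~\cite{fes}),
or equivalently if
\begin{equation} \label{apf}
\sum_{t=1}^{\infty}\frac1{|G:G[t]|}=\infty.
\end{equation}
Let $\B$ be the category of pairs $(K,G)$ consisting of a local field
$K$ of characteristic $p$ and a compact APF subgroup $G$ of $\Aut(K)$.
The morphisms from $(K,G)$ to $(K',G')$ are the continuous embeddings
$\theta:K\ra K'$ with the following properties:
\begin{enumerate}
\item The extension $K'/\theta(K)$ is finite and separable.
\item $G'$ preserves $\theta(K)$, and the automorphisms of $K$ that it
induces form an open subgroup of $G$.
\end{enumerate}

For $E/F\in\A$ the Galois group acts on the field of norms $X_F(E)$ of
Fontaine and Wintenberger as an APF group \cite{cn}.  Hence there is a
functor
\begin{equation}
\f:\A\ra\B,\qquad\f(E/F)=(X_F(E),\Gal(E/F)).
\end{equation}
Our main result is:

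\begin{theorem} \label{main}
The functor $\f:\A\ra\B$ is fully faithful and essentially surjective.
In particular, a compact group of automorphisms of a local field of
characteristic $p$ comes from the field of norms of an APF Galois
extension if and only if it satisfies (\ref{apf}).
\end{theorem}

Condition (\ref{apf}) is not automatic.  It fails, for instance, for
the whole group $\Aut(K)$ when the residue field is finite.

The comparison of automorphism groups of power series fields with
Galois groups goes back to Fontaine \cite{fon}.  Wintenberger proved
that $\f$ is fully faithful on $p$-adic Lie extensions \cite{Wlie},
and that its essential image contains the abelian $p$-adic Lie groups
\cite{Wab,WZp}.  Laubie \cite{lie} pursued the question for
nonabelian Lie groups, notably solvable ones.  For finite residue
fields, Laubie \cite{ram} showed that every closed abelian group has
the ramification filtration of a Galois group, and Keating \cite{kea}
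proved the equivalence of categories for arbitrary totally ramified
abelian extensions.  When the residue field is finite, full
faithfulness is also closely related to the theorems of Mochizuki
\cite{moc} and Abrashkin \cite{abr}, which recover a local field from
its filtered absolute Galois group.

The proof in \cite{kea} is a reduction to Lie groups, and depends on
commutativity and on the finiteness of the residue field.  Our proof
is direct, and does not use the Lie case.  When $G=G[1]$, a finite
quotient of $G$ acts on $K$ up to a small error.  We perturb the field
so that a central element of order $p$ acts exactly, using a power
series taken from Lubin's proof \cite{lub} of Sen's theorem.  (This
step may change the characteristic.)  The remaining quotient group then
acts on the fixed field up to an error that we can estimate, and we
repeat.  Condition (\ref{apf}) implies that the resulting approximate
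towers converge to a Galois tower.

For solvable groups no ramification hypothesis is needed:

\begin{cor} \label{solv}
Let $K$ be a local field of characteristic $p$.  Every compact
subgroup of $\Aut(K)$ which has an open solvable subgroup is APF.
Hence $\f$ restricts to an equivalence from the solvable
(resp.\ abelian) extensions in $\A$ to the category of all pairs
$(K,G)$ with $G$ compact and solvable (resp.\ abelian).
\end{cor}

If the residue field is finite then closed subgroups of $\Aut(K)$ are
compact and totally ramified abelian extensions are APF, so we recover
the theorem of \cite{kea}.  In that paper all residue fields are
identified with one field $k$.  We have not built this into $\A$ and
$\B$, because the maps on residue fields induced by $\rho$ and
$\f(\rho)$ differ by a power of Frobenius \cite[\S2]{kea}.
This power is trivial when $\rho$ is an isomorphism, so
$k$-isomorphisms correspond to $k$-isomorphisms.

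For a local field $L$ we write $\O_L$, $\M_L$ and $v_L$ for the ring
of integers, its maximal ideal, and the valuation with
$v_L(L^{\times})=\Z$.  Given a perfect field $k$ of characteristic $p$
we let $W$ be its ring of Witt vectors, $[a]\in W$ the Teichm\"uller
lift of $a\in k$, and $S=W[[Y]]$.  For $f\in S$ we write $\ord(f)$ for
the $Y$-adic order, and $f^{(n)}$ for the series obtained by applying
the $n$th power of Frobenius to the coefficients ($n\in\Z$).  The
$n$th iterate of $f\in YS$ is $f^{\circ n}$.  Lower bounds for
valuations and orders are allowed to be real numbers.

\section{The field of norms and close local fields}

We first list the properties of the field of norms that will be used.
We then prove the estimates for cyclic extensions of degree $p$ on
which Theorem~\ref{main} rests.

If $E/F\in\A$ is finite then $X_F(E)=E$ by convention.  If $E/F$ is
infinite then an element of $X_F(E)$ is a norm-compatible family
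$\alpha=(\alpha_L)$, indexed by the finite subextensions $L/F$ of
$E/F$.  Thus $X_F(E)=X_L(E)$ for each such $L$.  A morphism
$\rho:E/F\ra E'/F'$ acts by
\begin{equation} \label{onmaps}
\f(\rho)(\alpha)_{L'}=\rho(\alpha_{\rho^{-1}(L')})
\end{equation}
for all sufficiently large finite subextensions $L'/F'$ of $E'/F'$
\cite[3.1.1]{cn}.  The field of norms is also defined for APF
extensions of $F$ which are not Galois, and is functorial for
$F$-embeddings of finite degree.  We denote the upper ramification
subgroups of a Galois group $G$ by $G(x)$.

\begin{prop}[Wintenberger] \label{norms}
Let $E/F\in\A$ be infinite, and put $K=X_F(E)$ and $G=\Gal(E/F)$.
\smallskip \\
(a) $K$ is a local field of characteristic $p$, and $G$ is identified,
as a topological group, with a compact APF subgroup of $\Aut(K)$.  We
have $G[x]=G(\phi_G(x))$ for $x\ge0$. \smallskip \\
(b) Suppose $G=G[1]$.  Then $\alpha\mapsto\alpha_F$ identifies the
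residue field of $K$ with the residue field $k$ of $F$.  Let $L/F$ be
a subextension of degree $p^n$ and let $l$ be the minimum of $i_K$ on
$\Gal(E/L)$.  Then $v_K(\alpha)=v_L(\alpha_L)$, and
$\alpha\mapsto\alpha_L$ gives a surjective ring homomorphism
$\O_K\ra\O_L/\M_L^{\lceil(p-1)l/p\rceil}$ which takes $[a]$ to
$[a^{p^{-n}}]$ for $a\in k$. \smallskip \\
(c) Every finite separable extension $\tilde{E}$ of $E$ is APF over
$F$, and $\tilde{E}\mapsto X_F(\tilde{E})$ is an equivalence from the
category of finite separable extensions of $E$ to that of $K$.
\end{prop}

\proof See \cite{cn}: 2.1.3 and 3.3.4 for (a), 2.2.1 and 2.3.1 for
(b), and 1.2.3 and 3.2.2 for (c). \qed \medskip

For the rest of this section we fix $k$.  A {\em pointed field} is a
pair $(L,\pi)$, where $L$ is a local field whose residue field is
identified with $k$ and $\pi$ is a uniformizer of $L$.  Then $\O_L$ is
a $W$-algebra, so elements of $S$ can be evaluated at $\pi$.  Call
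$\sum[a_j]Y^j\in S$ a Teichm\"uller series.  Each $x\in\O_L$ is the
value at $\pi$ of a unique Teichm\"uller series, which we call the
{\em expansion} of $x$.  For Teichm\"uller series $f_1,f_2$ we have
\begin{equation}
v_L(f_1(\pi)-f_2(\pi))=\ord(f_1-f_2),
\end{equation}
and we use this without comment.

If $\xi\in p+YS$ then $\xi,Y$ generate the maximal ideal of the
two-dimensional regular local ring $S$.  Hence $S/(\xi)$ is a complete
discrete valuation ring with uniformizer $Y$, and defines a pointed
field.  Every pointed field $(L,\pi)$ arises in this way, with
$\xi=p-\epsilon$ and $\epsilon$ the expansion of $p$.  Let
$(L_1,\pi_1)$ and $(L_2,\pi_2)$ be pointed fields in which $p$ has
expansions $\epsilon_1$ and $\epsilon_2$.  For $s>0$ we say that they
are {\em $s$-close} if $\ord(\epsilon_1-\epsilon_2)\ge s$.  This is a
version with coordinates of the notion of close fields studied by
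Krasner and Deligne \cite{del}.

\begin{lemma} \label{close}
(a) $(L_1,\pi_1)$ and $(L_2,\pi_2)$ are $s$-close if and only if there
is $\xi\in p+YS$ with $v_{L_j}(\xi(\pi_j))\ge s$ for $j=1,2$.
\smallskip \\
(b) Suppose they are $s$-close.  If $h\in Y^aS$ and
$v_{L_1}(h(\pi_1))\ge a+s$ then $v_{L_2}(h(\pi_2))\ge a+s$.
\end{lemma}

\proof We may take $s$ to be an integer.  If the fields are $s$-close
then $\xi=p-\epsilon_1$ has the stated property.  Given any such
$\xi$, the surjections $S/(\xi,Y^s)\ra\O_{L_j}/\M_{L_j}^s$ are
bijective, since both sides have length $s$.  So for $h\in S$ the
condition $v_{L_j}(h(\pi_j))\ge s$ is independent of $j$.  Applying
this to $p-\epsilon_1$ completes the proof of (a), and applying it to
$h/Y^a$ gives (b). \qed \medskip

Let $l\ge1$ and $f\in Y+Y^{l+1}S^{\times}$.  Following Lubin
\cite{lub} we consider the series
\begin{equation}
\xi_f=\frac{f^{\circ p}(Y)-Y}{f(Y)-Y},
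\end{equation}
whose zeros are periodic points of $f$.  (Fields generated by periodic
points are also studied in \cite{trunc}.)

\begin{lemma} \label{lubin}
We have $\xi_f\in p+YS$.  The pointed field $(L_f,\pi_f)$ defined by
$\xi_f$ has a $W$-linear automorphism $\sigma_f$ of order $p$ such
that $\sigma_f(\pi_f)=f(\pi_f)$.
\end{lemma}

\proof If $f=Y+cY^{l+1}+\cdots$ then
$f^{\circ p}=Y+pcY^{l+1}+\cdots$, which gives the first statement.
The automorphism $h\mapsto h\circ f$ of $S$ sends $f^{\circ a}-Y$ to
$f(f^{\circ a})-f(Y)$, which is a unit multiple of $f^{\circ a}-Y$.
Hence it preserves the ideal $(\xi_f)$.  The induced automorphism of
$S/(\xi_f)$ moves $\pi_f$, and its $p$th power fixes $\pi_f$.
\qed \medskip

Let $L/L'$ be a totally ramified cyclic extension of degree $p$ with
generator $\sigma$ and ramification break $l=i_L(\sigma)$.  In this
situation we write $v=v_L$ and $v'=v_{L'}$, and we let $\n$ and $\Tr$
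be the norm and trace.  Put
\begin{equation}
\lambda_l(x)=\frac{x+(p-1)l}{p},\qquad
\phi_l(x)=\min\{x,\lambda_l(x)\}.
\end{equation}
For $x,y\in\O_L$ we have
\begin{equation} \label{trace}
v'(\Tr(x))\ge\lambda_l(v(x)),\qquad
\n(x+y)=\n(x)+\n(y)+\Tr(w)
\end{equation}
(see \cite[V\,\S3]{cl}).  Here $w$ is the sum of the products
$\prod_{a\in J}\sigma^a(x)\prod_{a\notin J}\sigma^a(y)$, where $J$
runs over a fixed set of representatives for the nonempty proper
subsets of $\Z/p\Z$ modulo translation.  It follows that for
uniformizers $x,y$ of $L$ and $t>0$,
\begin{equation} \label{lip}
v(x-y)\ge1+t\quad\Longrightarrow\quad
v'(\n(x)-\n(y))\ge1+\phi_l(t).
\end{equation}

The next lemma is a small refinement of \cite[Prop.\,2.2.1]{cn}.

\begin{lemma} \label{frob}
Let $\pi$ be a uniformizer of $L$, put $\pi'=\n(\pi)$, and let
$h\in Y+Y^{m+1}S$ with $m\ge1$.  Then
$v'(\n(h(\pi))-h^{(1)}(\pi'))\ge1+\lambda_l(m)$.
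\end{lemma}

\proof By (\ref{trace}) the norm gives a ring homomorphism
$\O_L\ra\O_{L'}/\M_{L'}^{\lceil\lambda_l(0)\rceil}$, and $p=\Tr(1)$
vanishes in the target.  This map takes $[a]$ to $[a^p]$ and $\pi$ to
$\pi'$, so it takes $g(\pi)$ to $g^{(1)}(\pi')$ for all $g\in S$.
Write $h=Y(1+Y^mg)$.  By (\ref{trace}), $\n(1+\pi^mg(\pi))$ differs
from $1+(\pi')^m\n(g(\pi))$ by an element of valuation at least
$\lambda_l(m)$.  Since $m+\lambda_l(0)\ge\lambda_l(m)$ the lemma
follows. \qed \medskip

The following proposition is the main estimate of the paper.  It says
how well $L'$ and the norm are determined by an approximation to
$\sigma$.  The two fields in the statement need not have the same
characteristic.

\begin{prop} \label{compare}
For $j=1,2$ let $(L_j,\pi_j)$ be a pointed field, let $\sigma_j$ be a
continuous $W$-linear automorphism of $L_j$ of order $p$ with fixed
field $L_j'$, and put $\pi_j'=\n(\pi_j)$.  Suppose that there are
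$l\ge1$, $s>0$ and $f\in Y+Y^{l+1}S^{\times}$ such that
\begin{equation} \label{hyp}
v(\sigma_j(\pi_j)-f(\pi_j))\ge1+l+s\qquad(j=1,2).
\end{equation}
(a) The pointed fields $(L_j,\pi_j)$ are $s$-close, and the pointed
fields $(L_j',\pi_j')$ are $\lambda_l(s)$-close. \smallskip \\
(b) Let $1\le m\le l$, and let $h,h'\in Y+Y^{m+1}S$ be two series such
that $\n(h(\pi_1))=h'(\pi_1')$.  Then
$v'(\n(h(\pi_2))-h'(\pi_2'))\ge1+\phi_l(m+s)$.
\end{prop}

\proof We may replace $s$ by $\lceil s\rceil$.  Both extensions have
break $l$.  By (\ref{hyp}) and induction,
$v(\sigma_j^a(\pi_j)-f^{\circ a}(\pi_j))\ge1+l+s$ for all $a\ge1$.
Taking $a=p$ gives $v(\xi_f(\pi_j))\ge s$, so the $(L_j,\pi_j)$ are
$s$-close by Lemma~\ref{close}(a).

We now work in $\O=\O_{L_1}\times\O_{L_2}$, with $\pi=(\pi_1,\pi_2)$,
$\pi'=(\pi_1',\pi_2')$, $\sigma=(\sigma_1,\sigma_2)$ and
$\Delta=\sigma-1$.  Let
\begin{equation}
D=\{g(\pi):g\in S\}+\pi^s\O.
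\end{equation}
This is a closed $W$-subalgebra of $\O$, and $g(\pi)+\pi^sx$ is a unit
of $D$ whenever $g\in S^{\times}$ and $x\in\O$.  By
Lemma~\ref{close}(b),
\begin{equation} \label{zero}
(0,x)\in D\quad\Longrightarrow\quad v(x)\ge s.
\end{equation}
Hypothesis (\ref{hyp}) gives $\Delta\pi\in\pi^{l+1}D^{\times}$.  Hence
$\Delta(\pi^a)\in\pi^{a+l}D$ for $a\ge0$.  Since also
$\Delta(\pi^{a+s}\O)\subset\pi^{a+s+l}\O$, we get
$\Delta(\pi^aD)\subset\pi^{a+l}D$.  In particular $\sigma$ preserves
$\pi^aD$, and $\pi'\in\pi^pD$.  The relation $(1+\Delta)^p=1$ gives
\begin{equation}
-\Delta^p\pi=p\cdot\sum_{a=1}^{p-1}\frac1p\binom pa\Delta^a\pi.
\end{equation}
The left side lies in $\pi^{pl+1}D$, and the sum on the right lies in
$\pi^{l+1}D^{\times}$.  Therefore $p\in\pi^{(p-1)l}D$.  As
$\Tr\in\Delta^{p-1}+p\Z[\Delta]$, it follows that
\begin{equation} \label{trD}
\Tr(\pi^aD)\subset\pi^{a+(p-1)l}D\qquad(a\ge0).
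\end{equation}

Let $y=(y_1,y_2)\in\Tr(\pi^aD)$, and let $q$ be the expansion of $y_1$
in $(L_1',\pi_1')$.  By (\ref{trD}) we have $\ord(q)\ge\lambda_l(a)$,
so $y-q(\pi')$ lies in $\pi^{a+(p-1)l}D$.  Its first component is
zero, so (\ref{zero}) gives
\begin{equation} \label{match}
v'(y_2-q(\pi_2'))\ge\lambda_l(a+s).
\end{equation}
For $a=0$ and $y=\Tr(1)=p$ this is the second assertion of (a).

To prove (b), choose $a_e\in k$ for $m\le e<m+s$ so that
$g=Y\prod_e(1+[a_e]Y^e)$ satisfies $v(h(\pi_j)-g(\pi_j))\ge1+m+s$ for
$j=1$.  Since $h-g\in Y^{m+1}S$, the same holds for $j=2$ by
Lemma~\ref{close}(b).  By (\ref{trace}),
\begin{equation}
\n(1+[a_e]\pi^e)\in1+[a_e^p](\pi')^e+\Tr(\pi^mD).
\end{equation}
Let $q_e$ be the series attached as above to the trace term, so that
$\ord(q_e)\ge\lambda_l(m)\ge m$.  Put
$h_0=Y\prod_e(1+[a_e^p]Y^e+q_e)$.  Then (\ref{lip}) and (\ref{match})
give
\begin{equation} \label{h0}
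v'(\n(h(\pi_j))-h_0(\pi_j'))\ge1+\phi_l(m+s)\qquad(j=1,2).
\end{equation}
So the value of $h'-h_0\in Y^{m+1}S$ at $\pi_1'$ has valuation at
least $1+\phi_l(m+s)$.  Since $0<\phi_l(m+s)-m\le\lambda_l(s)$, part
(a) and Lemma~\ref{close}(b) give the same bound at $\pi_2'$.
Together with (\ref{h0}) this proves (b). \qed

\section{Proof of Theorem \ref{main}}

In neither category is there a morphism between an object with finite
group and an object with infinite group.  On objects with finite
group, $(K,G)\mapsto K/K^G$ is inverse to $\f$.  So we only consider
infinite groups.  Most of the work goes into showing that $(K,G)$ lies
in the essential image of $\f$ when $G=G[1]$.  After that we prove
that $\f$ is faithful and full, and finally we remove the assumption
$G=G[1]$.

Let $(K,G)\in\B$ with $G=G[1]$ infinite.  Write $K=k((T))$ and
$i=i_K$, and let $P_{\gamma}$ be the expansion of $\gamma(T)$ in
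$(K,T)$.  For each integer $x\ge1$ the group $G[x]/G[x+1]$ is a finite
elementary abelian $p$-group which is central in $G/G[x+1]$.  We can
therefore refine the ramification filtration to a sequence
$G=G_0\supset G_1\supset\cdots$ of open normal subgroups with
$|G_n:G_{n+1}|=p$.  The function $i$ takes a constant value $l_n$ on
$G_n\smallsetminus G_{n+1}$, with $1\le l_0\le l_1\le\cdots$ and
$l_n\ra\infty$.  Put $\Gamma_n=G/G_n$.  For $g\in\Gamma_n$ with
$g\ne1$ the number $i(g)\le l_{n-1}$ is well-defined, and we put
$i(1)=\infty$.  For each $n$ fix a generator $z_n$ of the central
subgroup $G_n/G_{n+1}$ of $\Gamma_{n+1}$, and a set-theoretic section
$g\mapsto\hat{g}$ of $\Gamma_{n+1}\ra\Gamma_n$ with $\hat{1}=1$.

Put $l_n=0$ for $n<0$, and define
\begin{equation}
c_n=l_n-l_{n-1},\qquad b_n=l_n-l_{n-1}-l_{n-2},\qquad
u_n=\phi_G(l_n)=\sum_{j=0}^n\frac{c_j}{p^j}.
\end{equation}
Since $G$ is APF we have $u_n\ra\infty$.  Hence
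\begin{equation} \label{Bn}
B_n:=\sum_{j=0}^n\frac{b_j-b_{j-1}}{p^j}
=u_n-\frac{u_{n-1}}p-\frac{u_{n-2}}{p^2}\ge\frac{u_n}4
\end{equation}
also tends to infinity, and the set
\begin{equation}
\R=\{n\ge0:B_n\ge B_j\mbox{ for }0\le j\le n\}
\end{equation}
is infinite.  For $n\in\R$ and $0\le j\le n$ put
$r_{n,j}=b_j+p^j(B_n-B_j)$.  Using
$B_{j+1}-B_j=(b_{j+1}-b_j)/p^{j+1}$ we get
\begin{equation} \label{rec}
r_{n,j}=\frac{r_{n,j+1}+(p-1)b_j}{p}\qquad(0\le j<n).
\end{equation}
Since $n\in\R$ we have $r_{n,j}\ge b_j$, so (\ref{rec}) implies
\begin{equation} \label{mono}
b_n=r_{n,n}\ge r_{n,n-1}\ge\dots\ge r_{n,0}=B_n>0.
\end{equation}

A {\em model of level $n$} is a family
$M=(\epsilon,(f_g)_{g\in\Gamma_n})$ of Teichm\"uller series such that
$\epsilon\in YS$ and $\ord(f_g-Y)=i(g)+1$ for all $g$.  In particular
$f_1=Y$.  The pointed field $(L,\pi)$ of $M$ is the one defined by
$p-\epsilon$.  For real $r$ we say that $M$ is {\em $r$-accurate} if
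\begin{equation} \label{acc}
v_L\bigl(f_h(f_g(\pi))-f_{gh}(\pi)\bigr)\ge
1+r+\min\{i(g)+i(h),\;l_{n-1}+l_{n-2}\}
\end{equation}
for all $g,h\in\Gamma_n$, and that $M$ is {\em exact} if it is
$r$-accurate for all $r$.  Two models of level $n$, with series
$f_{1,g}$ and $f_{2,g}$, are {\em $s$-close} if
$\ord(f_{1,g}-f_{2,g})\ge1+i(g)+s$ for all $g\ne1$.

Let $M$ be a model of level $n+1$ which is $r$-accurate for some
$r>0$.  Applying Lemma~\ref{lubin} to $f=f_{z_n}$ gives a pointed
field $(\tilde{L},\pit)$ and an automorphism $\sigma$ of order $p$
with $\sigma(\pit)=f(\pit)$.  Let $L'$ be the fixed field of $\sigma$
and put $\pi'=\n(\pit)$.  Let $\epsilon'$ be the expansion of $p$ in
$(L',\pi')$, and for $g\in\Gamma_n$ let $f_g'$ be the Teichm\"uller
series such that
\begin{equation}
f_g'(\pi')=\n(f_{\hat{g}}(\pit)).
\end{equation}
We define $\nu(M)=(\epsilon',(f_g')_{g\in\Gamma_n})$.

\begin{lemma} \label{descent}
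In this situation $(L,\pi)$ and $(\tilde{L},\pit)$ are
$(r+l_{n-1})$-close, and $\nu(M)$ is an $r'$-accurate model of level
$n$, where
\begin{equation}
r'=\min\left\{r,\;\frac{r+(p-1)b_n}{p}\right\}.
\end{equation}
\end{lemma}

\proof Put $z=z_n$ and $l=l_n$.  Applying (\ref{acc}) to the pairs
$(z^a,z)$ and using induction on $a$ we get
\begin{equation} \label{power}
v_L(f^{\circ a}(\pi)-f_{z^a}(\pi))\ge1+r+l+l_{n-1}\qquad(a\ge0).
\end{equation}
For $a=p$ this says that $v_L(\xi_f(\pi))\ge r+l_{n-1}$.  The first
assertion now follows from Lemma~\ref{close}(a).

Let $g\in\Gamma_n$ with $g\ne1$, and put $x=\hat{g}$ and $m=i(g)$, so
that $m\le l_{n-1}\le l$.  To see that $\nu(M)$ is a model we must
check that $\ord(f_g'-Y)=m+1$.  If $m<l$ then $\lambda_l(m)>m$, and
this follows from Lemma~\ref{frob}.  Suppose $m=l$.  For
$y\in\Gamma_{n+1}$ with $i(y)=l$ let $[\beta_y]$ be the coefficient
of $Y^{l+1}$ in $f_y$.  Each $z^ax$ has $i(z^ax)=l$, and (\ref{acc})
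gives $\beta_x+a\beta_z=\beta_{z^ax}\ne0$.  The kernel of the map
\begin{equation}
(1+\M_{\tilde{L}}^l)/(1+\M_{\tilde{L}}^{l+1})\longrightarrow
(1+\M_{L'}^l)/(1+\M_{L'}^{l+1})
\end{equation}
induced by the norm is generated by $\sigma(\pit)/\pit$
\cite[V\,\S3, Prop.\,5]{cl}.  Hence it does not contain
$f_x(\pit)/\pit$, as required.

It remains to prove (\ref{acc}) for $\nu(M)$.  This is trivial if $g$
or $h$ is 1, so let $g,x,m$ be as above and let $h\in\Gamma_n$ with
$h\ne1$.  Put $y=\hat{h}$, $m'=i(h)$ and $d=\min\{m,m'\}$, and write
$xy=z^aw$ with $w=\widehat{gh}$ and $0\le a<p$.  We have
$m+m'\le l+l_{n-1}$ and $i(z^a)+i(w)\ge l+d\ge m+m'$.  So
(\ref{power}), together with (\ref{acc}) for the pairs $(x,y)$ and
$(z^a,w)$, gives
\begin{equation}
v_L\bigl(f_y(f_x(\pi))-f_w(f^{\circ a}(\pi))\bigr)\ge1+r+m+m'.
\end{equation}
The series $f_y\circ f_x-f_w\circ f^{\circ a}$ lies in $Y^{1+d}S$, and
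$m+m'-d\le l_{n-1}$.  By the first assertion and
Lemma~\ref{close}(b), the same inequality holds in
$(\tilde{L},\pit)$.  The element
$f_w(f^{\circ a}(\pit))=\sigma^a(f_w(\pit))$ has norm $f_{gh}'(\pi')$.
Hence by (\ref{lip}),
\begin{equation} \label{first}
v'\bigl(\n(f_y(f_x(\pit)))-f_{gh}'(\pi')\bigr)\ge1+\phi_l(r+m+m').
\end{equation}

Next we use the relation $xz=zx$.  By (\ref{acc}) it implies
\begin{equation}
v_L\bigl(f_x(f(\pi))-f(f_x(\pi))\bigr)\ge1+r+m+l.
\end{equation}
Both $f_x\circ f$ and $f\circ f_x$ are congruent to $f_x+f-Y$ modulo
$Y^{1+m+l}$.  So by Lemma~\ref{close}(b) this inequality also holds in
$(\tilde{L},\pit)$.  In other words, the uniformizer $\pi_2=f_x(\pit)$
of $\tilde{L}$ satisfies $v(\sigma(\pi_2)-f(\pi_2))\ge1+l+(r+m)$.
Apply Proposition~\ref{compare}(b) with $L_1=L_2=\tilde{L}$,
$\sigma_1=\sigma_2=\sigma$, $\pi_1=\pit$ and $s=r+m$, to the two
series $f_y,f_h'\in Y+Y^{m'+1}S$.  Since $\n(\pi_2)=f_g'(\pi')$ we
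obtain
\begin{equation} \label{second}
v'\bigl(\n(f_y(f_x(\pit)))-f_h'(f_g'(\pi'))\bigr)
\ge1+\phi_l(r+m+m').
\end{equation}
Finally, put $e=\min\{m+m',\,l_{n-1}+l_{n-2}\}$.  Then $l-e\ge b_n$,
so
\begin{equation}
\phi_l(r+m+m')\ge\phi_l(r+e)
=e+\min\left\{r,\frac{r+(p-1)(l-e)}p\right\}\ge e+r'.
\end{equation}
Thus (\ref{first}) and (\ref{second}) show that $\nu(M)$ is
$r'$-accurate. \qed

\begin{lemma} \label{cont}
Let $s>0$, and let $M_1,M_2$ be $s$-close models of level $n+1$ on
which $\nu$ is defined.  Put $s'=\min\{s,(s+(p-1)c_n)/p\}$.  Then
$\nu(M_1)$ and $\nu(M_2)$ are $s'$-close, and so are their pointed
fields.
\end{lemma}

\proof Put $l=l_n$.  The fields $(\tilde{L}_j,\pit_j)$ used to define
$\nu(M_j)$ satisfy (\ref{hyp}) with $f=f_{1,z_n}$.  As
$\lambda_l(s)\ge s'$, the statement about pointed fields follows from
Proposition~\ref{compare}(a).  Let $g\in\Gamma_n$ with $g\ne1$ and put
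$m=i(g)$.  By (\ref{lip}) and Proposition~\ref{compare}(b), each of
$f_{2,g}'(\pi_2')$ and $f_{1,g}'(\pi_2')$ differs from
$\n(f_{1,\hat{g}}(\pit_2))$ by an element of valuation at least
$1+\phi_l(m+s)$.  Since $l-m\ge c_n$ we have $\phi_l(m+s)\ge m+s'$.
\qed \medskip

A {\em chain} is a sequence $M_0,M_1,\dots,M_t$ in which $M_j$ is a
model of level $j$ and $M_j=\nu(M_{j+1})$ for $j<t$.  We say that a
model of level $t\ge n$ is {\em $n$-adapted} if
\begin{equation} \label{adapt}
\ord\bigl(f_{\gamma G_t}^{(t)}-P_{\gamma}\bigr)\ge
1+i(\gamma)+\tfrac12c_n
\qquad\mbox{for all }\gamma\in G\smallsetminus G_n.
\end{equation}
If $\gamma'\in\gamma G_t$ then
$\ord(P_{\gamma}-P_{\gamma'})\ge1+l_t$, while
$l_t\ge i(\gamma)+c_n$ for $\gamma\notin G_n$.  So it is enough to
check (\ref{adapt}) for one $\gamma$ in each coset of $G_t$.

\begin{lemma} \label{stable}
(a) If the last term of a chain is $n$-adapted then so are all its
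terms of level $\ge n$. \smallskip \\
(b) Let $n\in\R$, and consider two chains, possibly of different
lengths, whose last terms are $n$-adapted.  For $j<n$ their terms of
level $j$ are congruent modulo $Y^{\lceil B_n/2\rceil}$, in the sense
that this congruence holds for $\epsilon$ and for every $f_g$.
\end{lemma}

\proof (a) Suppose $t\ge n$ and $M_{t+1}$ is $n$-adapted.  Let
$g\in\Gamma_t$ lie outside $G_n/G_t$, and put $m=i(g)\le l_{n-1}$.  By
Lemma~\ref{frob},
\begin{equation}
\ord\bigl(f_g'-f_{\hat{g}}^{(1)}\bigr)\ge1+\lambda_{l_t}(m)
=1+m+\tfrac{p-1}p(l_t-m)\ge1+m+\tfrac12c_n.
\end{equation}
Hence $M_t$ satisfies (\ref{adapt}) for any $\gamma$ representing
$\hat{g}$, and so $M_t$ is $n$-adapted.

(b) By (a) the terms of level $n$ are $\frac12c_n$-close, hence
$\frac12r_{n,n}$-close.  We have $c_j\ge\max\{b_j,0\}\ge\frac12b_j$.
So by Lemma~\ref{cont}, (\ref{rec}), (\ref{mono}) and descending
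induction, the terms of level $j<n$ are $\frac12r_{n,j}$-close, and so
are their pointed fields.  Since $r_{n,j}\ge B_n$ we are done.
\qed \medskip

Suppose $\Gamma_n$ acts continuously and $W$-linearly on a pointed
field $(L,\pi)$, with $i_L(g)=i(g)$ for all $g$.  Then the expansions
of $p$ and of the elements $g(\pi)$ form an exact model of level $n$.

\begin{lemma} \label{exact}
Every exact model comes from such an action.  If $M$ comes from an
action of $\Gamma_{n+1}$ on $(L,\pi)$, then $\nu(M)$ comes from the
induced action of $\Gamma_n$ on the fixed field of $z_n$, with
uniformizer $\n(\pi)$.
\end{lemma}

\proof There is nothing to prove at level 0, so let $M$ be exact of
level $n+1$.  By Lemma~\ref{descent} the pointed fields $(L,\pi)$ and
$(\tilde{L},\pit)$ are $s$-close for all $s$, so we may identify them.
Let $g\in\Gamma_{n+1}$ and put $f=f_{z_n}$.  Since $z_n$ is central,
exactness gives $\sigma(f_g(\pi))=f_g(f(\pi))=f(f_g(\pi))$.  By
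Proposition~\ref{compare}(a), $(L,\pi)$ and $(L,f_g(\pi))$ are
$s$-close for all $s$.  Hence there is a continuous $W$-linear
automorphism of $L$ which takes $\pi$ to $f_g(\pi)$.  By exactness
these automorphisms define an action of $\Gamma_{n+1}$.  The last
assertion holds because $\n(\hat{g}(\pi))=\hat{g}(\n(\pi))$ for
$g\in\Gamma_n$. \qed

\begin{prop} \label{wild}
If $(K,G)\in\B$ and $G=G[1]$ then $(K,G)$ is isomorphic to $\f(E/F)$
for some $E/F\in\A$.
\end{prop}

\proof Let $t\in\R$.  Choose a representative $\gamma\in G$ for each
$g\in\Gamma_t$, with 1 representing 1, and put
$f_g=P_{\gamma}^{(-t)}$ and $\epsilon=0$.  This defines a model
$M_{t,t}$ of level $t$ which is $n$-adapted for all $n\le t$.  The
left side of (\ref{acc}) is at least $1+l_t$, so $M_{t,t}$ is
$b_t$-accurate.  By Lemma~\ref{descent}, (\ref{rec}) and (\ref{mono})
we can apply $\nu$ repeatedly to get a chain
$M_{t,0},\dots,M_{t,t}$ in which $M_{t,j}$ is $r_{t,j}$-accurate.  In
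particular every term is $B_t$-accurate.

Fix $j$.  If $n,t,t'\in\R$ and $t,t'\ge n>j$, then $M_{t,j}$ and
$M_{t',j}$ are congruent modulo $Y^{\lceil B_n/2\rceil}$ by
Lemma~\ref{stable}(b).  So as $t\ra\infty$ in $\R$ the models
$M_{t,j}$ converge $Y$-adically to a model
$M_j=(\epsilon_j,(f_{j,g})_{g\in\Gamma_j})$.  Let $a\ge1$.  For large
$t$ the relations $f_h\circ f_g-f_{gh}\in(p-\epsilon,Y^a)$ hold for
$M_{t,j}$, and they depend only on the model modulo $Y^a$.  Hence they
hold for $M_j$, and so $M_j$ is exact.  By Lemma~\ref{cont} we have
$\nu(M_{j+1})=M_j$, and by Lemma~\ref{stable}(a) the model $M_j$ is
$j$-adapted.

Let $(F_j,\pi_j)$ be the pointed field of $M_j$.  By
Lemma~\ref{exact} these fields form a tower
$F=F_0\subset F_1\subset\cdots$, the $\pi_j$ are compatible under the
norms, and $F_j/F$ is a totally ramified Galois extension with group
$\Gamma_j$ such that $i_{F_j}(g)=i(g)$.  Put $E=\bigcup_jF_j$.  Then
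$\Gal(E/F)=G$, and $\Gal(E/F)(x)=G_j$ for $u_{j-1}<x\le u_j$.  Since
$u_j\ra\infty$ we have $E/F\in\A$.  The smallest ramification break
of $E/F_j$ is $l_j$.

The sequence $(\pi_j)$ defines a uniformizer $\Pi$ of $X_F(E)$.  For
$\gamma\in G$ let $Q_{\gamma}$ be the expansion of $\gamma(\Pi)$ in
$(X_F(E),\Pi)$.  Proposition~\ref{norms}(b) gives
\begin{equation} \label{limit}
\ord\bigl(f_{j,\gamma G_j}^{(j)}-Q_{\gamma}\bigr)\ge\tfrac12l_j.
\end{equation}
Comparing with (\ref{adapt}) we get
$\ord(P_{\gamma}-Q_{\gamma})\ge\frac12c_j$ whenever
$\gamma\notin G_j$.  For $j\in\R$ we have $c_j\ge b_j\ge B_j$, so
$P_{\gamma}=Q_{\gamma}$ for all $\gamma$.  Therefore the
$k$-isomorphism $K\ra X_F(E)$ which takes $T$ to $\Pi$ is
$G$-equivariant. \qed \medskip

We turn to faithfulness.  From now on $E/F$ and $E'/F'$ are arbitrary
infinite extensions in $\A$, and we write $\f(E/F)=(K,G)$ and
$\f(E'/F')=(K',G')$.  Let $\rho_1,\rho_2:E/F\ra E'/F'$ be morphisms
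with $\f(\rho_1)=\f(\rho_2)$.  Define $\rho_j^*:G'\ra G$ by
$\gamma'\circ\rho_j=\rho_j\circ\rho_j^*(\gamma')$.  Applying $\f$ to
this formula, and using the fact that $G$ acts faithfully on $K$, we
get $\rho_1^*=\rho_2^*$.  For a finite subextension $L'/F'$ of
$E'/F'$, the field $L=\rho_j^{-1}(L')$ is the fixed field of
$\rho_j^*(\Gal(E'/L'))$, so it does not depend on $j$.  If $L'$ is
large then $\rho_1(\alpha_L)=\rho_2(\alpha_L)$ for all $\alpha\in K$,
by (\ref{onmaps}).  Moreover Proposition~\ref{norms}(b) then applies
to $E/L$, so the elements $\alpha_L$ include a uniformizer of $L$ and
representatives for all the residue classes.  By continuity $\rho_1$
and $\rho_2$ agree on $L$.  The fields $L$ exhaust $E$, so
$\rho_1=\rho_2$.

To prove that $\f$ is full we start with isomorphisms.

\begin{prop} \label{isom}
Every $\B$-isomorphism $\tau:\f(E/F)\ra\f(E'/F')$ is induced by a
unique $\A$-isomorphism $E/F\ra E'/F'$.
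\end{prop}

\proof Uniqueness has just been proved.  Suppose first that $G=G[1]$.
Write $K=k((T))$ and use the notation introduced above for $(K,G)$.
By means of $\tau$ we identify $(K',G')$ with $(K,G)$.  Then the
residue fields of $F$ and $F'$ are both identified with $k$, as in
Proposition~\ref{norms}(b).

Let $F_j\subset E$ be the fixed field of $G_j$, and let $\pi_j$ be the
$F_j$-component of $T$.  Since the upper numbering is compatible with
quotients, Proposition~\ref{norms}(a) gives $i_{F_j}(g)=i(g)$ for
$g\in\Gamma_j$.  So $(F_j,\pi_j)$ defines an exact model $M_j$, and
$\nu(M_{j+1})=M_j$ by Lemma~\ref{exact}.  In the same way $E'/F'$
gives pointed fields $(F_j',\pi_j')$ and exact models $M_j'$.  By
Proposition~\ref{norms}(b) both sequences satisfy (\ref{limit}) with
$Q_{\gamma}=P_{\gamma}$.  Hence for each $n\in\R$ the models $M_t$ and
$M_t'$ are $n$-adapted for all large $t$.  Applying
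Lemma~\ref{stable}(b) and letting $n\ra\infty$ we find that
$M_j=M_j'$ for every $j$.

It follows that there are $W$-linear $G$-equivariant isomorphisms
$F_j\ra F_j'$ which take $\pi_j$ to $\pi_j'$.  These commute with the
norms, so they are compatible with each other.  Their union is an
$\A$-isomorphism $\rho:E/F\ra E'/F'$.  The maps $\f(\rho)$ and $\tau$
agree on $k$ and on $T$, so they are equal.

In general let $L\subset E$ and $L'\subset E'$ be the fixed fields of
$G[1]$ and $G'[1]$.  Then $\tau$ is also an isomorphism from $\f(E/L)$
to $\f(E'/L')$, so $\tau=\f(\rho)$ for an isomorphism
$\rho:E/L\ra E'/L'$.  Let $\gamma\in G$ and put
$\gamma'=\tau\gamma\tau^{-1}\in G'$.  The morphisms $\rho\circ\gamma$
and $\gamma'\circ\rho$ from $E/L$ to $E'/L'$ have the same image under
$\f$, so they are equal.  Hence $\rho(F)=F'$. \qed \medskip

The passage from isomorphisms to arbitrary morphisms follows the
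argument at the end of \cite{kea}.  Let $\theta:(K,G)\ra(K',G')$ be a
morphism.  By Proposition~\ref{norms}(c) there are a finite separable
extension $\tilde{E}/E$ and a field isomorphism
$\tau:X_F(\tilde{E})\ra K'$ which extends $\theta$.  Let $H$ be the
group of $F$-automorphisms of $\tilde{E}$.  If $\tilde{E}=E(\beta)$
then $\tilde{E}/F(\beta)$ is Galois, so $\tilde{E}^H$ is a finite
extension of $F$.  Thus $\tilde{E}/\tilde{E}^H\in\A$, and $H$ is
identified with a compact subgroup of $\Aut(X_F(\tilde{E}))$.

Put $\tilde{G}=\tau^{-1}G'\tau$.  An element $\tilde{\gamma}$ of
$\tilde{G}$ restricts on $K$ to some $\gamma\in G$.  Apply
Proposition~\ref{norms}(c) to the two extensions of $E$ given by the
inclusion $\iota:E\ra\tilde{E}$ and by $\iota\circ\gamma$.  We find
that $\tilde{\gamma}$ is induced by an automorphism of $\tilde{E}$
which extends $\gamma$.  Hence $\tilde{G}$ is a compact subgroup of
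$H$.  The restriction map $H\ra G$ has finite kernel and takes
$\tilde{G}$ to an open subgroup of $G$, so $\tilde{G}$ is open in $H$.
Its fixed field $\tilde{F}$ is therefore finite and separable over
$F$.  Now $\iota$ is a morphism from $E/F$ to $\tilde{E}/\tilde{F}$,
and $\tau$ is an isomorphism from $\f(\tilde{E}/\tilde{F})$ to
$\f(E'/F')$.  By Proposition~\ref{isom} we have $\tau=\f(\rho)$ for
some $\rho$, and then $\theta=\f(\rho\circ\iota)$.  So $\f$ is full.

Finally, let $(K,G)$ be any object of $\B$ with $G$ infinite.  By
Proposition~\ref{wild} we may assume that $(K,G[1])=\f(E/L)$ for some
$E/L\in\A$.  Since $G$ normalizes $G[1]$, Proposition~\ref{isom} gives
an action of $G$ on $E$ which preserves $L$ and induces the given
action on $K$.  An element of $G$ acts trivially on $L$ if and only if
it lies in $\Gal(E/L)=G[1]$.  Hence the finite group $G/G[1]$ acts
faithfully on $L$, and its fixed field $F$ is a local field with
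$[L:F]=|G:G[1]|$.  As $E^G=F$, the extension $E/F$ is Galois.
Comparing the indices of $G[1]$ shows that $\Gal(E/F)=G$.  Since $E/L$
is APF and $L/F$ is finite, $E/F$ is APF \cite[1.2.3]{cn}.  Thus
$(K,G)=\f(E/F)$, and the proof of Theorem~\ref{main} is complete.

\section{Proof of Corollary \ref{solv}}

Let $K$ be a local field of characteristic $p$ and let $G$ be a
compact subgroup of $\Aut(K)$.  Condition (\ref{apf}) holds for finite
groups, and it holds for $G$ if and only if it holds for an open
subgroup of $G$.  So we may assume that $G=G[1]$.  With respect to the
Haar measure of total mass 1 we then have
\begin{equation} \label{haar}
\phi_G(x)=\int_G\min\{i_K(\gamma),x\}\,d\gamma.
\end{equation}
Hence $G$ is APF if and only if $\int_Gi_K(\gamma)\,d\gamma=\infty$.

\begin{lemma} \label{ext}
Let $H$ be a closed normal APF subgroup of infinite index in $G$.
Then there is a local field $F$ of characteristic $p$ and a continuous
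embedding $G/H\ra\Aut(F)$, with $G/H=(G/H)[1]$, such that $G$ is APF
if and only if $G/H$ is APF.
\end{lemma}

\proof By Theorem~\ref{main} we may write $(K,H)=\f(E/F)$, and the
action of $G$ on $K$ comes from an action on $E$ which preserves $F$.
This action is trivial on the residue field, and $G/H$ acts faithfully
on $F$.  A local field of characteristic 0 has only finitely many
$W$-linear automorphisms, so $F$ has characteristic $p$.

Let $L\subset E$ be the fixed field of some $H[x]$; it is stable under
$G$.  Let $\pi$ be a uniformizer of $L$ and let $q$ be its minimal
polynomial over $F$.  For $\gamma\in G\smallsetminus H$ let
$q^{\gamma}$ be obtained by applying $\gamma$ to the coefficients of
$q$.  Then
\begin{equation}
(q^{\gamma}-q)(\pi)=\prod_{\eta\in\Gal(L/F)}(\pi-\gamma\eta(\pi)).
\end{equation}
Since $q$ is Eisenstein, the constant term on the left has smaller
valuation than all the other terms, namely $[L:F](i_F(\gamma)+1)$.
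Hence $i_F(\gamma)$ is the average of the numbers $i_L(\gamma\eta)$
(cf.~\cite[IV\,\S1, Prop.\,3]{cl}).  The function $i_K$ is bounded on
the compact set $\gamma H$.  So for large $x$ we have $i_L=i_K$ on
$\gamma H$, by Proposition~\ref{norms}(b) if $H$ is infinite, and
because $L=K$ if $H$ is finite.  Therefore
\begin{equation} \label{avg}
i_F(\gamma)=\int_Hi_K(\gamma\eta)\,d\eta.
\end{equation}
This also holds for $\gamma\in H$, since both sides are then infinite.
By (\ref{haar}) and (\ref{avg}), $i_K(\gamma)\ge t$ implies
$i_F(\gamma)\ge\phi_H(t)$.  So $G/H\ra\Aut(F)$ is continuous and
$G/H=(G/H)[1]$.  Integrating (\ref{avg}) over $G/H$ gives
$\int_{G/H}i_F=\int_Gi_K$, which proves the lemma. \qed \medskip

We now show that $G$ is APF if it is solvable, arguing for all fields
$K$ at once.  If $G\cong\Z_p$ is generated by $\gamma$ then the
numbers $l_n=i_K(\gamma^{p^n})$ are strictly increasing, and
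$l_n\equiv l_{n-1}\pmod{p^n}$ by Sen's theorem \cite{sen}.  Hence
$\phi_G(l_n)-\phi_G(l_{n-1})\ge1$, and $G$ is APF.  By Lemma~\ref{ext}
and induction on the number of generators, $G$ is APF whenever it is
abelian and topologically finitely generated.

Next let $G$ be any infinite abelian group, and let $l$ be an integer
such that $G[l]\ne G[l+1]$.  As in \cite{kea} we choose a
topologically finitely generated closed subgroup $H$ with
$HG[l+1]=G$.  Then $|H:H[t]|=|G:G[t]|$ for $t\le l+1$.  By
Theorem~\ref{main} applied to $H$, the number $\phi_G(l)=\phi_H(l)$ is
an upper ramification break of an abelian extension of a local field.
It is therefore an integer, by the Hasse-Arf theorem
\cite[V\,\S7]{cl}.  There are infinitely many such $l$, and $\phi_G$
is strictly increasing, so $G$ is APF.

The solvable case follows from the abelian case by Lemma~\ref{ext} and
induction on the length of the closed derived series.  This proves the
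first assertion of Corollary~\ref{solv}, and the second follows from
Theorem~\ref{main}.

\end{document}
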